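\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\hreal}{h^{\mathrm{real}}}
\newcommand{\hmod}{h^{\mathrm{mod}}}
\newcommand{\maxload}{\operatorname{maxload}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\title{A Fourth-Root Upper Bound for Linear Hashing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear hashing sends a key \(x\in\{0,\ldots,u-1\}\) to the bin \(((sx+t)\bmod p)\bmod n\), where \(p\) is prime and \(s,t\) are random.
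For \(n\) keys, the best published bound on its expected maximum load is \(n^{1/3+o(1)}\).
The same exponent has stood since 2000 for the real version of the problem, a question of Koml\'os and Ruzsa about dilates of integer sets modulo one.
We prove an upper bound of \(n^{1/4+o(1)}\).
It holds for real linear hashing on arbitrary integer keys, for modular linear hashing with any prime \(p\ge nu\), and, on polynomial-size universes, for a random prime \(p\in(u,2u]\).
The bound comes from a sharp moment estimate: in the real setting, the worst-case \(q\)-th moment of the maximum load is \(n^{q-2+o(1)}\) for every \(q\ge8/3\).
The main ingredient is a bound on the number of differences for which a set can have many points in a short arithmetic progression.
The same method proves the polynomial-length arithmetic Kakeya conjecture for \(D\) differences and progressions of length at least \(D^{1/3}\).
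\end{abstract}

\section{Introduction}
\label{sec:intro}

The slowest operation in a chained hash table is governed by the number of keys in the fullest bin.
When \(n\) keys are placed in \(n\) bins independently at random, this \defn{maximum load} is typically \(\Theta(\log n/\log\log n)\).
The hash functions used in practice have far less randomness, and it is a basic problem to determine how much worse they can be.

The standard example is \defn{modular linear hashing}, due to Carter and Wegman~\cite{CW}.
Write \([k]=\{0,\ldots,k-1\}\).
Given a prime \(p>u\ge n\) and uniformly random \(s,t\in[p]\), it places the key \(x\in[u]\) in the bin
\[
 \hmod_{s,t}(x)=\bigl((sx+t)\bmod p\bigr)\bmod n.
\]
Its continuous counterpart is \defn{real linear hashing}, which draws a uniformly random seed \(a\in[0,1)\) and uses the fractional part of \(ax\):
\[
 \hreal_a(x)=\lfloor n\{ax\}\rfloor.
\]

Counting colliding pairs bounds the expected maximum load of either family by \(O(\sqrt n)\).
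Konyagin, Ruzsa, and Schlag~\cite{KRS} obtained \(n^{1/3+o(1)}\) in the real setting, and Knudsen~\cite{Knudsen} obtained \(O((n\log n)^{1/3})\) in the modular setting.
Recently, Bakshi, Conway, Koml\'os, Kuszmaul, and Westover~\cite{BCKKW} proved a lower bound of \(\exp(\Omega(\log n/\log\log n))\), which was found independently by Zamir~\cite{Zamir}.
Bakshi et al.\ also showed that the two settings are equivalent for \(p>n^2u\), and that an \(n^{o(1)}\) upper bound would imply the polynomial-length arithmetic Kakeya conjecture.
Their work leaves the exponent \(1/3\) unchanged.

\paragraph{This paper: From the cube root to the fourth root.}
We prove that every set \(X\) of \(n\) integers satisfies
\begin{equation}
 \Pr_a\bigl[\maxload_X(\hreal_a)\ge k\bigr]\le n^{o(1)}\left(\frac{n^{1/4}}{k}\right)^{8/3}
 \label{eq:intro}
\end{equation}
for every \(k\ge1\) (Theorem~\ref{thm:main}).
The expected maximum load is therefore at most \(n^{1/4+o(1)}\).
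In particular, \(X\) has a dilate modulo one with at most \(n^{1/4+o(1)}\) points in every interval of length \(1/n\).
This improves the bound of \cite{KRS} for the problem of Koml\'os and Ruzsa \cite[Problem 17(4)]{Montgomery}.

The estimate passes to modular linear hashing for every prime \(p\ge nu\), and to multiply--add--shift hashing~\cite{Dietz} under the same condition on the modulus.
When \(u=n^{O(1)}\), the bound on the expectation also holds for a random prime \(p\in(u,2u]\).
Our argument does not cover a fixed prime with \(u<p<nu\), and we do not claim that \(1/4\) is the correct exponent for the expectation.

\paragraph{A sharp moment bound.}
For the \(L^{8/3}\) norm of the maximum load, the exponent \(1/4\) is correct.
The keys \(X=[n]\) all share a bin when \(a<n^{-2}\), so the \(q\)-th moment of the maximum load can be as large as \(n^{q-2}\).
The earlier bounds show that this example is essentially the worst one for \(q\ge3\).
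Inequality \eqref{eq:intro} extends the range to \(q\ge8/3\).

\paragraph{Progress on arithmetic Kakeya.}
Let \(F_k(D)\) be the least size of a set of integers that contains a \(k\)-term progression with each of the differences \(1,\ldots,D\).
The polynomial-length arithmetic Kakeya conjecture, which goes back to Bourgain (see \cite[Equation (1.1)]{GR} and \cite[Conjecture 4.1]{BCKKW}), says that \(F_{\lfloor D^\eta\rfloor}(D)\ge D^{1-o(1)}\) for each fixed \(\eta>0\).
Second-moment arguments give this for \(\eta\ge1/2\)~\cite{GP}.
We prove it for all \(\eta\ge1/3\) (Theorem~\ref{thm:kakeya}).

\paragraph{The approach.}
We draw each key \(x\) in the plane at the point \((x,\lfloor ax\rfloor)\), and look at the shape of a heavy bin.
If the bin is far from collinear, then dividing the seed by a prime of size about \(k\) produces many non-collinear triples that collide at scale about \(1/(nk)\), and such triples are rare.
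Otherwise many keys of the bin lie in an arithmetic progression, possibly as a sparse subset.
Long progressions are unlikely to fit in a bin, so the main task is to limit the number of differences that short ones can have.

For this we compare two estimates on the additive energy of the keys.
Progressions with distinct differences are nearly orthogonal in Fourier space, which forces the energy to be small.
But each progression supplies many three-term linear relations with small coefficients, which forces the energy to be large.

\paragraph{Roadmap.}
Section~\ref{sec:outline} states the main theorem and reduces it to three propositions, which are proved in Sections~\ref{sec:spread}, \ref{sec:aligned}, and~\ref{sec:rich}.
Section~\ref{sec:consequences} contains the consequences for hashing and the arithmetic Kakeya bound.
Two arithmetic lemmas, which make the results independent of the size of the keys, are proved in Appendix~\ref{app:lemmas}.

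\subsection{Related Work}

\paragraph{The two cube-root bounds.}
The proof in \cite{KRS} counts colliding triples, building on Alon and Peres~\cite{AP}; see also \cite[Proposition 3.4]{BCKKW}.
Knudsen~\cite{Knudsen} instead divides the seed by primes and counts colliding pairs at a finer scale.
Section~\ref{sec:spread} uses his dilation argument, including his observation that the bins arising from two different primes overlap in at most one place.
What we add there is the restriction to non-collinear triples, which saves another factor of \(k\).

\paragraph{Linear maps over finite fields.}
For random linear maps \(\mathbb F_n^2\to\mathbb F_n\), Alon, Dietzfelbinger, Miltersen, Petrank, and Tardos~\cite{ADMPT} constructed \(n\) keys with expected maximum load \(\Omega(n^{1/3})\).
The analogue of our theorem is thus false for that family.
Over \(\mathbb F_2\), by contrast, a random matrix matches fully random hashing~\cite{JKZ}.
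Dhar and Dvir~\cite{DD} obtained two-sided load guarantees from finite-field Kakeya theorems.

\paragraph{Unions of progressions.}
Gilboa and Pinchasi~\cite{GP} showed that \(D\) progressions of length \(k\) with distinct differences cover at least \(kD^{1/2-o(1)}\) points.
The sums--differences method of Katz and Tao~\cite{KT} gives \(\Omega(D^{0.596})\) points once \(k\) is a large constant.
Our bounds contain the term \(k^{3/2}D^{1/2}\), which has the form of Wolff's bound for Euclidean Kakeya sets~\cite{Wolff}.
The fact that a sum of lines in many directions has a small Fourier transform was used by Oberlin~\cite{Oberlin}, and by Fraser, Harris, and Kroon~\cite{FHK}, to bound the Fourier dimension of Kakeya sets.
Lemma~\ref{lem:energy} is an arithmetic use of that idea.

\section{Splitting the Problem into Three Parts}
\label{sec:outline}

Fix a set \(X\) of \(n\) integers, whose elements we call keys, and let
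\[
 L(a)=\maxload_X(\hreal_a)=\max_{i\in[n]}\bigl|\{x\in X:\hreal_a(x)=i\}\bigr|.
\]

\begin{theorem}
\label{thm:main}
For every \(\varepsilon>0\) there is a constant \(C_\varepsilon\) such that, for every set of \(n\) integers and every positive integer \(k\),
\[
 \Pr_a[L(a)\ge k]\le C_\varepsilon\,\frac{n^{2/3+\varepsilon}}{k^{8/3}}.
\]
\end{theorem}

\paragraph{Conventions.}
Throughout the proof we fix \(0<\varepsilon<1/100\) and assume that \(n\) is large in terms of \(\varepsilon\).
The notation \(U\lesssim V\) means \(U\le C_\varepsilon n^{C\varepsilon}V\), where \(C\) is absolute.
We write \(\|\theta\|\) for the distance from \(\theta\) to \(\Z\), and \(e(\theta)=e^{2\pi i\theta}\).
For a nonzero integer \(y\), we have \(\Pr_a[\|ay\|<\delta]\le2\delta\).
The \defn{height} of a reduced fraction \(\alpha/\beta\) is \(\max(|\alpha|,|\beta|)\).

We use three classical facts.
The number \(\tau(m)\) of positive divisors of \(m\) is \(O_\delta(m^\delta)\) for every \(\delta>0\).
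For \(B\ge2\), there are \(\Theta(B/\log B)\) primes in \((B,2B]\).
Finally, by the Szemer\'edi--Trotter theorem~\cite{ST}, for any \(k\) points in \(\mathbb R^2\) and any \(r\ge2\), the number of lines containing at least \(r\) of the points is \(O(k^2/r^3+k/r)\).

\paragraph{Lifting keys to the plane.}
The \defn{lift} of a key \(x\) under the seed \(a\) is
\[
 P_a(x)=(x,\lfloor ax\rfloor)\in\Z^2.
\]
A set of keys is \defn{collinear} for \(a\) if its lifts lie on a line.
It is \defn{aligned} if it is collinear and also lies in one bin of \(\hreal_a\).
Put \(j_a(v)=\lfloor av+1/2\rfloor\).
If two keys \(x,z\) share a bin and \(v=x-z\), then
\begin{equation}
 P_a(x)-P_a(z)=(v,j_a(v))
 \qquad\text{and}\qquad
 |av-j_a(v)|<1/n.
 \label{eq:difference}
\end{equation}

We will need these vectors to have few divisors.
Call \(a\) \defn{regular} if, for every nonzero \(v\in X-X\), at most \(n^\varepsilon\) positive integers \(b\le n^4\) divide both \(v\) and \(j_a(v)\).

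\begin{lemma}
\label{lem:regular}
The probability that \(a\) is not regular is \(O_\varepsilon(n^{-2})\).
\end{lemma}

\begin{proof}
Fix \(v\), let \(N\) count the integers \(b\) in question, and let \(r=\lceil5/\varepsilon\rceil\).
The integer \(j_a(v)\) is uniformly distributed modulo \(|v|\).
Hence
\[
 \E[N^r]\le\sum_{b_1,\ldots,b_r\le n^4}\frac1{\operatorname{lcm}(b_1,\ldots,b_r)}
 \le\sum_{m\le n^{4r}}\frac{\tau(m)^r}{m}=O_\varepsilon(n).
\]
So \(\Pr[N>n^\varepsilon]=O_\varepsilon(n^{-4})\), and there are fewer than \(n^2\) choices of \(v\).
\end{proof}

\paragraph{Part 1: Bins that are spread out.}
Our first proposition says that a heavy bin is unlikely unless there is an aligned set of nearly the same size.

\begin{proposition}
\label{prop:spread}
Let \(n^{1/4}\le k\le n\).
Let \(\mathcal B\) be the set of regular seeds \(a\) for which \(L(a)\ge k\) and every aligned set has fewer than \(kn^{-2\varepsilon}\) keys.
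Then \(\Pr[a\in\mathcal B]\lesssim n/k^4\).
\end{proposition}

\paragraph{Part 2: Aligned sets.}
For positive integers \(k\) and \(K\), call a positive integer \(y\) a \defn{\((k,K)\)-rich difference} if, for some integer \(x\), the progression \(\{x+\lambda y:\lambda\in\Z,\ |\lambda|\le K\}\) contains at least \(k\) keys.
The next proposition traces almost every large aligned set to a rich difference for which \(K\) is small.

\begin{proposition}
\label{prop:aligned}
Let \(n^{1/5}\le k\le n\), let \(K_0\ge1\), and put \(k_1=\lceil kn^{-3\varepsilon}\rceil\).
The following holds outside a set of seeds of measure \(\lesssim n^{-2}+n/(k^2K_0)\).
If \(a\) has an aligned set of \(k\) keys, then there are a power of two \(K<2K_0\) and a \((k_1,K)\)-rich difference \(y\) with \(\|ay\|<2/(nK)\).
\end{proposition}

\paragraph{Part 3: Counting rich differences.}
The last proposition is a density version of an arithmetic Kakeya bound.
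It does not involve the seed.

\begin{proposition}
\label{prop:rich}
Let \(100\le k\le n\) and \(K\le n^2\).
The number \(D\) of \((k,K)\)-rich differences satisfies
\[
 \frac DK\lesssim\frac{Kn^{3/2}}{k^4}+\frac{n^2}{k^4}+\frac{n^{5/3}}{k^{8/3}}.
\]
\end{proposition}

\paragraph{The final upper bound.}
We now combine the three parts.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume \(n^{1/4}\le k\le n\), since the claim is otherwise trivial.
Put \(k'=\lceil kn^{-2\varepsilon}\rceil\) and \(K_0=kn^{1/4}\).
By Lemma~\ref{lem:regular} and Proposition~\ref{prop:spread}, outside a set of measure \(\lesssim n^{-2}+n/k^4\), every seed with \(L(a)\ge k\) has an aligned set of \(k'\) keys.

Apply Proposition~\ref{prop:aligned} to \(k'\) and \(K_0\).
Its exceptional set has measure \(\lesssim n^{-2}+n^{3/4}/k^3\), and its parameter \(k_1\) satisfies \(k_1\ge kn^{-5\varepsilon}\ge100\).
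Fix a power of two \(K<2K_0\), and let \(D\) be the number of \((k_1,K)\)-rich differences.
By Proposition~\ref{prop:rich}, the probability that one of them satisfies \(\|ay\|<2/(nK)\) is at most
\[
 \frac{4D}{nK}\lesssim\frac{n^{3/4}}{k^3}+\frac n{k^4}+\frac{n^{2/3}}{k^{8/3}}.
\]
There are \(O(\log n)\) choices of \(K\).
With \(w=n/k^4\), we conclude that
\[
 \Pr[L(a)\ge k]\lesssim n^{-2}+w+w^{3/4}+w^{2/3}.
\]
Since \(n^{-3}\le w\le1\), each term is at most \(w^{2/3}\).
Rescaling \(\varepsilon\) finishes the proof.
\end{proof}

\section{Bins That Are Spread Out in the Plane}
\label{sec:spread}

This section proves Proposition~\ref{prop:spread}.
Put
\[
 R=n^{2\varepsilon},\qquad B=k/R,\qquad\delta=1/(nB),
\]
and let \(\mathcal P\) be the set of primes in \((B,2B]\).
For a seed \(c\), let \(Z(c)\) count the ordered triples of keys that are not collinear for \(c\) and whose fractional parts \(\{cx\}\) differ pairwise by less than \(\delta\).
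We estimate the mean of \(Z\) from both sides.
The upper bound is, up to a constant, what three-wise independence would give.

\begin{lemma}
\label{lem:triangles}
\(\E_c[Z(c)]\le8n^3\delta^2\).
\end{lemma}

\begin{proof}
Fix distinct keys \(x,x',x''\).
Write \(x'-x=gw\) and \(x''-x=gw'\), with \(g\ge1\) and \(\gcd(w,w')=1\), and assume by symmetry that \(|w|\ge|w'|\).
The number \(\theta=gc\) is uniform modulo one.
If the triple is counted, then there are integers \(j,j'\) with
\[
 |\theta w-j|<\delta,\qquad|\theta w'-j'|<\delta,\qquad\Delta\coloneqq wj'-w'j\ne0.
\]
Here \(|\Delta|<2\delta|w|\), so there are at most \(4\delta|w|\) possibilities for the nonzero integer \(\Delta\).
Each determines \(j\) modulo \(w\), and thereby confines \(\theta\) modulo one to an arc of length \(2\delta/|w|\).
The triple is therefore counted with probability at most \(8\delta^2\).
\end{proof}

For each \(a\in\mathcal B\), let \(S_a\) be the lexicographically first set of \(k\) keys sharing a bin.
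Given \(b\in\mathcal P\) and \(i\in[b]\), split \(S_a\) into \(b\) \defn{cells}, where cell \(r\in[b]\) consists of the keys with \(\lfloor ax\rfloor+ix\equiv r\pmod b\).
For the seed \(c=(a+i)/b\), the keys in cell \(r\) satisfy
\begin{equation}
 \{cx\}=\frac{r+\{ax\}}b,
 \qquad
 \lfloor cx\rfloor=\frac{\lfloor ax\rfloor+ix-r}b.
 \label{eq:cells}
\end{equation}
By the first identity, the values \(\{cx\}\) within a cell differ by less than \(1/(nb)<\delta\).
By the second, a cell is collinear for \(c\) if and only if it is collinear for \(a\).

Call \((a,b,i)\) \defn{productive} if at least \(k/4\) keys of \(S_a\) lie in cells that are not collinear.

\begin{lemma}
\label{lem:productive}
Fix \(a\in\mathcal B\).
Choose \(b\in\mathcal P\) uniformly, and then \(i\in[b]\) uniformly.
Then \((a,b,i)\) is productive with probability at least \(1/2\).
\end{lemma}

\begin{proof}
Call an ordered pair of distinct keys of \(S_a\) \defn{crowded} if the line through their lifts contains at least \(R/8\) points of \(P_a(S_a)\).
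Let \(W\) be the number of crowded pairs.
No line contains \(k/R\) or more of these points, because \(a\in\mathcal B\).
Summing the Szemer\'edi--Trotter bound over dyadic values of \(r\) from \(R/8\) to \(k/R\) gives
\begin{equation}
 W=O\Bigl(\sum_r\bigl(k^2/r+kr\bigr)\Bigr)=O(k^2/R)=O(k^2n^{-2\varepsilon}).
 \label{eq:crowded}
\end{equation}

Suppose that \((a,b,i)\) is not productive.
The cells with fewer than \(R/8\) keys hold at most \(2B\cdot R/8=k/4\) keys in total.
So at least \(k/2\) keys lie in collinear cells of size at least \(R/8\), and at least \((k/2)(R/8-1)\ge kR/32\) crowded pairs lie within cells.

By \eqref{eq:difference}, a pair with difference \(v\) lies within a cell exactly when \(j_a(v)+iv\equiv0\pmod b\).
This congruence has at most one solution \(i\), unless \(b\) divides both \(v\) and \(j_a(v)\).
As \(a\) is regular, the pair lies within a cell with probability at most \(1/B+n^\varepsilon/|\mathcal P|=O(n^\varepsilon\log n/B)\).
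If the lemma failed, then taking expectations would give
\[
 kR/64\le W\cdot O(n^\varepsilon\log n/B).
\]
Since \(RB=k\), this says that \(W=\Omega(k^2n^{-\varepsilon}/\log n)\), contradicting \eqref{eq:crowded}.
\end{proof}

We now fix \(c\) and vary the prime.
Let \(\mathcal P(c)\) be the set of \(b\in\mathcal P\) such that \(\{bc\}\in\mathcal B\) and \((\{bc\},b,\lfloor bc\rfloor)\) is productive.
Each \(b\in\mathcal P(c)\) comes with a family of cells satisfying \eqref{eq:cells} for this same seed \(c\).

\begin{lemma}
\label{lem:disjoint}
For every seed \(c\), we have \(Z(c)\ge k|\mathcal P(c)|/48\).
\end{lemma}

\begin{proof}
Let \(b\ne b'\) belong to \(\mathcal P(c)\).
As in \cite[Lemma 1]{Knudsen}, there is at most one intersecting pair consisting of a cell of \(b\) and a cell of \(b'\).
To check this, suppose that \(x_1\) lies in cells \(r_1,r_1'\) of the two families, and that \(x_2\) lies in cells \(r_2,r_2'\).
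Evaluating \(\{cx_1\}-\{cx_2\}\) in two ways using \eqref{eq:cells} gives
\[
 \bigl|(r_1-r_2)b'-(r_1'-r_2')b\bigr|<\frac{b+b'}n\le\frac{4B}n<1.
\]
The left side is thus zero.
Since \(b,b'\) are distinct primes, \(r_1=r_2\) and \(r_1'=r_2'\).

Define a function \(\phi_b\) on ordered pairs of distinct keys as follows.
Its value is \(1/(s-1)\) if the pair lies in a non-collinear cell of \(b\) of size \(s\), and zero otherwise.
Such a cell has \(s\ge3\), and it contributes \(s\) to \(\|\phi_b\|_1\) and \(s/(s-1)\) to \(\|\phi_b\|_2^2\).
Hence \(\|\phi_b\|_1\ge k/4\) and \(\|\phi_b\|_2^2\le k\).
For \(b\ne b'\), at most one pair of cells contributes to \(\langle\phi_b,\phi_{b'}\rangle\).
If these cells have sizes \(s,s'\) and share \(\sigma\) keys, then
\[
 \langle\phi_b,\phi_{b'}\rangle=\frac{\sigma(\sigma-1)}{(s-1)(s'-1)}\le2.
\]
Let \(N=|\mathcal P(c)|\), which is at most \(k\) and which we may assume is positive.
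By Cauchy--Schwarz, the support of \(\sum_b\phi_b\) has size at least
\[
 \frac{(Nk/4)^2}{Nk+2N^2}\ge\frac{Nk}{48}.
\]
Every pair in this support lies in a non-collinear cell, so a third key of that cell extends it to a triple counted by \(Z(c)\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
For fixed \(b\) and uniform \(c\), the pair \((\{bc\},\lfloor bc\rfloor)\) is uniform on \([0,1)\times[b]\).
Lemma~\ref{lem:productive} therefore gives \(\E_c|\mathcal P(c)|\ge\frac12|\mathcal P|\Pr[a\in\mathcal B]\).
By Lemmas~\ref{lem:triangles} and~\ref{lem:disjoint},
\[
 \frac{k|\mathcal P|}{96}\Pr[a\in\mathcal B]\le\E_c[Z(c)]\le\frac{8n}{B^2}.
\]
The proposition follows because \(B\gtrsim k\) and \(|\mathcal P|\gtrsim k\).
\end{proof}

\section{From Aligned Sets to Short Progressions}
\label{sec:aligned}

This section proves Proposition~\ref{prop:aligned}.
The starting point is that an aligned set spanning a long progression forces a very good rational approximation to the seed.

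\begin{lemma}
\label{lem:step}
Let \(S\) be aligned for \(a\), let \(z\in S\), and let \(V\) be a nonempty subset of \((S-z)\setminus\{0\}\).
Put \(y=\gcd(V)>0\) and \(K=\max_{v\in V}|v|/y\).
Then \(\|ay\|<1/(nK)\).
\end{lemma}

\begin{proof}
Let \(\rho\) be the slope of the line containing the lifts of \(S\).
By \eqref{eq:difference}, \(\rho v=j_a(v)\) is an integer for each \(v\in V\).
Since \(y\) is an integer combination of these \(v\), the number \(\rho y\) is an integer too.
Applying \eqref{eq:difference} to an element of largest absolute value gives \(|a-\rho|Ky<1/n\).
\end{proof}

We want to take a union bound over the possible values of \(y\).
If the keys have polynomial size, then each difference \(v\) has few divisors, and so is compatible with few values of \(y\).
For arbitrary keys we use the following substitute, proved in Appendix~\ref{app:lemmas}.

\begin{lemma}
\label{lem:candidates}
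Let \(V\) be a set of at most \(n\) nonzero integers.
One can assign to each \(v\in V\) a set \(Y(v)\) of positive integers, with \(|Y(v)|\lesssim1\), so that the following holds.
If \(y_0\) is a positive integer and \(V_0\) is a nonempty subset of \(V\cap\{\lambda y_0:\lambda\in\Z,\ |\lambda|\le n^4\}\), then some \(V_1\subseteq V_0\) satisfies
\[
 |V_1|\ge n^{-\varepsilon}|V_0|
 \qquad\text{and}\qquad
 \gcd(V_1)\in Y(v)\text{ for every }v\in V_1.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:aligned}]
For each key \(z\), apply Lemma~\ref{lem:candidates} to \((X-z)\setminus\{0\}\), obtaining sets \(Y_z(v)\).
Call a pair \((z,y)\) \defn{popular} if \(y\in Y_z(v)\) for at least \(k_1\) values of \(v\).
This notion does not depend on the seed, and there are \(\lesssim n^2/k\) popular pairs.
We discard three sets of seeds.
\begin{enumerate}
\item Seeds that are not regular. Their measure is \(\lesssim n^{-2}\).
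\item Seeds with an aligned triple of distinct keys \(z,z+v,z+v'\) such that \(v/v'\) has height greater than \(n^4\).
Lemma~\ref{lem:step} then gives \(\|a\gcd(v,v')\|<n^{-5}\), so their measure is at most \(n^3\cdot2n^{-5}\).
\item Seeds for which at least \(k\) popular pairs \((z,y)\) satisfy \(\|ay\|<1/(nK_0)\).
The expected number of such pairs is \(\lesssim n/(kK_0)\), so by Markov's inequality these seeds have measure \(\lesssim n/(k^2K_0)\).
\end{enumerate}

Let \(a\) be a remaining seed with an aligned set \(S\) of size \(k\).
Fix \(z\in S\) and a nonzero \(v_0\in S-z\).
For each nonzero \(v\in S-z\), write \(v/v_0=\alpha/\beta\) in lowest terms with \(\beta>0\).
Since \(a\) is not of the second kind, \(|\alpha|,\beta\le n^4\).
Collinearity gives
\[
 (v,j_a(v))=\frac\alpha\beta\,(v_0,j_a(v_0)),
\]
so \(\beta\) divides both \(v_0\) and \(j_a(v_0)\).
By regularity, some set \(V_0\) of at least \((k-1)n^{-\varepsilon}\) of these differences shares one value of \(\beta\).
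Lemma~\ref{lem:candidates}, with \(y_0=|v_0|/\beta\), now supplies a set \(V_z\subseteq V_0\) of size at least \(k_1\) such that \((z,y_z)\) is popular, where \(y_z=\gcd(V_z)\).
Put \(K_z=\max_{v\in V_z}|v|/y_z\).
By Lemma~\ref{lem:step}, \(\|ay_z\|<1/(nK_z)\).

This construction applies to each of the \(k\) keys \(z\in S\).
Since \(a\) is not of the third kind, some \(z\) has \(K_z\le K_0\).
Let \(K\) be the power of two with \(K_z\le K<2K_z\).
Then the keys \(z+V_z\) show that \(y_z\) is \((k_1,K)\)-rich, and \(\|ay_z\|<2/(nK)\).
\end{proof}

\section{Counting Rich Differences}
\label{sec:rich}

This section proves Proposition~\ref{prop:rich}.
We repeatedly use the fact that dilates of a set by different small integers have little overlap.
Estimates of this kind are well known in connection with GCD sums; see \cite{AP,GP} for close relatives.
A short proof of the form we need is in Appendix~\ref{app:lemmas}.

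\begin{lemma}
\label{lem:dilates}
Let \(H\) be a positive integer, and let \(f:\Z\setminus\{0\}\to\mathbb C\) be supported on at most \(N\) points.
Then
\[
 \sum_{m\ne0}\Biggl(\sum_{\substack{bv=m\\0<|b|\le H}}|f(v)|\Biggr)^2
 \le C_\varepsilon(NH)^\varepsilon H\sum_v|f(v)|^2.
\]
\end{lemma}

In every application \(N,H\le n^{O(1)}\), so the right side is \(\lesssim H\|f\|_2^2\).

For a finite set \(A\subseteq\Z\), write
\[
 \widehat A(\xi)=\sum_{z\in A}e(z\xi),
 \qquad
 r_A(v)=\bigl|\{z\in A:z+v\in A\}\bigr|,
 \qquad
 \mathcal E(A)=\sum_vr_A(v)^2.
\]
Thus \(|\widehat A|^2\) has Fourier coefficients \(r_A(v)\), and \(\mathcal E(A)\) is the \defn{additive energy} of \(A\).
Let \(T_H(A)\) count the solutions of
\[
 \alpha z_1+\beta z_2+\gamma z_3=0,\qquad\alpha+\beta+\gamma=0,
\]
in which \(z_1,z_2,z_3\in A\) and \(\alpha,\beta,\gamma\) are nonzero integers of absolute value at most \(H\).

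\subsection{Many Relations Require Large Energy}

For one choice of coefficients, H\"older's inequality bounds the number of solutions by \(\sqrt{|A|\,\mathcal E(A)}\).
There are about \(H^2\) choices.
The next lemma shows that the energy term need only be paid about \(H\) times.
This saving is what lets us treat sparse subsets of progressions.

\begin{lemma}
\label{lem:relations}
If \(|A|\le n\) and \(H\le n^2\), then
\[
 T_H(A)\lesssim H^2n^{3/2}+H\sqrt{n\,\mathcal E(A)}.
\]
\end{lemma}

\begin{proof}
By orthogonality, \(T_H(A)\) is the sum of \(\int_0^1\widehat A(\alpha\xi)\widehat A(\beta\xi)\widehat A(\gamma\xi)\,d\xi\) over the admissible coefficients.
Bound the product of the last two factors by \(\frac12(|\widehat A(\beta\xi)|^2+|\widehat A(\gamma\xi)|^2)\).
By the symmetry between \(\beta\) and \(\gamma\),
\[
 T_H(A)\le\sum_{0<|\alpha|,|\beta|\le H}\int_0^1|\widehat A(\alpha\xi)|\,|\widehat A(\beta\xi)|^2\,d\xi.
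\]
Let \(w(v)\), for \(v\in\Z\), be the Fourier coefficients of the function \(|\widehat A|\).
Then \(\sum_v|w(v)|^2=|A|\le n\), and Parseval's identity gives
\[
 T_H(A)\le\sum_{0<|\alpha|,|\beta|\le H}\ \sum_{\alpha v'=\beta v}|w(v')|\,r_A(v).
\]
The terms with \(v=v'=0\) contribute at most \(4H^2n^{3/2}\).

In the other nonvanishing terms, \(v\) is a nonzero element of \(A-A\), and \(v'=\beta v/\alpha\) lies in a set \(V'\) of at most \(4H^2n^2\) nonzero integers.
Grouping by \(m=\alpha v'=\beta v\), their sum is
\[
 \sum_{m\ne0}
 \Biggl(\sum_{\substack{\alpha v'=m,\ v'\in V'\\0<|\alpha|\le H}}|w(v')|\Biggr)
 \Biggl(\sum_{\substack{\beta v=m\\0<|\beta|\le H}}r_A(v)\Biggr).
\]
By Cauchy--Schwarz and two applications of Lemma~\ref{lem:dilates}, this is \(\lesssim\sqrt{Hn}\cdot\sqrt{H\mathcal E(A)}\).
\end{proof}

\subsection{Rich Progressions Give Small Energy and Many Relations}

Let \(k\) and \(K\) be as in Proposition~\ref{prop:rich}, and let \(Y\) be the set of the \(D\) rich differences.
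We may assume \(D\ge1\), so that \(k\le2K+1\le3K\).
Each \(y\in Y\) is a difference of two keys divided by a positive integer that is at most \(2K\), so \(D\le2Kn^2\).

For each \(y\in Y\), choose a progression \(\{x_y+\lambda y:|\lambda|\le K\}\) containing at least \(k\) keys, and \defn{mark} exactly \(k\) of them.
Put
\[
 M=\frac{Dk}{2n},
 \qquad
 A=\{z\in X:z\text{ is marked at least }M\text{ times}\}.
\]
Of the \(Dk\) marks, at most \(nM=Dk/2\) fall outside \(A\).

To bound the energy of \(A\), we majorize it by the \emph{whole} progressions, including their points that are not keys.
The marked subsets are arbitrary, but the Fourier transform of a whole progression is known.

\begin{lemma}
\label{lem:energy}
\(\displaystyle\mathcal E(A)\lesssim\frac{n^3}{k^2}+\frac{n^4K}{Dk^2}\).
\end{lemma}

\begin{proof}
Define a nonnegative function on \(\Z\) by
\begin{equation}
 \mu(z)=\sum_{y\in Y}\ \sum_{|\lambda|<2K}\Bigl(1-\frac{|\lambda|}{2K}\Bigr)\mathbf 1[z=x_y+\lambda y].
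 \label{eq:mu}
\end{equation}
Each mark contributes at least \(1/2\), so \(\mu\ge M/2\) on \(A\).
The Fej\'er kernel \(\Phi(\xi)=\sum_{|\lambda|<2K}(1-|\lambda|/(2K))e(\lambda\xi)\) is nonnegative.
Hence \(\widehat\mu(\xi)=\sum_z\mu(z)e(z\xi)\) satisfies
\begin{equation}
 |\widehat\mu(\xi)|\le\sum_{y\in Y}\Phi(y\xi)=D+G(\xi),
 \label{eq:fejer}
\end{equation}
where \(G\) collects the terms with \(\lambda\ne0\).
Lemma~\ref{lem:dilates}, applied to the indicator function of \(Y\), gives \(\int_0^1|G|^2\lesssim DK\).

For every \(v\), we have \((M/2)\,r_A(v)\le\sum_{z\in A}\mu(z+v)\).
Square this inequality and sum over \(v\).
Using Parseval's identity, together with \(\int_0^1|\widehat A|^2\le n\) and \(|\widehat A|\le n\), we obtain
\[
 \frac{M^2}4\,\mathcal E(A)
 \le\int_0^1|\widehat A|^2|\widehat\mu|^2
 \le2D^2n+2n^2\int_0^1|G|^2
 \lesssim D^2n+n^2DK.
\]
Substituting the value of \(M\) proves the lemma.
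\end{proof}

Three points of one of our progressions satisfy a linear relation whose coefficients may be as large as \(2K\).
We obtain smaller coefficients by choosing the three points in a common subprogression.

\begin{lemma}
\label{lem:many}
For \(H=\lceil64K/k\rceil\), we have \(T_H(A)\gtrsim Dk^2\).
\end{lemma}

\begin{proof}
Let \(Y'\) be the set of \(y\in Y\) for which at least \(k/4\) of the marked keys lie in \(A\).
Counting marks gives \(Dk/2\le|Y'|k+Dk/4\), so \(|Y'|\ge D/4\).
Let \(I\) be the set of integers in \((k/32,k/16]\), so that \(|I|\ge k/64\).

Fix \(y\in Y'\) and \(b\in I\), and sort the indices \(\lambda\) of the marked keys \(x_y+\lambda y\in A\) into residue classes modulo \(b\).
At most \(2b\le k/8\) indices lie in classes of size at most two.
So at least \(k/8\) indices \(\lambda_1\) extend to a triple of distinct congruent indices \(\lambda_1,\lambda_2,\lambda_3\).
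Each such triple gives a solution counted by \(T_H(A)\), namely
\[
 z_i=x_y+\lambda_iy,
 \qquad
 (\alpha,\beta,\gamma)=\frac1b(\lambda_2-\lambda_3,\ \lambda_3-\lambda_1,\ \lambda_1-\lambda_2).
\]
The solution determines the product \(by=(z_2-z_3)/\alpha\).
Different products therefore give different solutions, and
\[
 T_H(A)\ge\frac k8\,\bigl|\{by:b\in I,\ y\in Y'\}\bigr|.
\]
By Lemma~\ref{lem:dilates}, the equation \(by=b'y'\) has \(\lesssim k|Y'|\) solutions with \(b,b'\in I\) and \(y,y'\in Y'\).
By Cauchy--Schwarz, the number of distinct products is \(\gtrsim(|I||Y'|)^2/(k|Y'|)\gtrsim Dk\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rich}]
Since \(100\le k\le3K\), the parameter \(H\) of Lemma~\ref{lem:many} is \(O(K/k)\) and is at most \(n^2\).
Lemmas~\ref{lem:relations}, \ref{lem:energy}, and~\ref{lem:many} give
\[
 Dk^2\lesssim\frac{K^2n^{3/2}}{k^2}+\frac Kk\left(\frac{n^2}k+\frac{n^{5/2}}k\sqrt{\frac KD}\right).
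\]
Dividing by \(Kk^2\), we get
\[
 \frac DK\lesssim\frac{Kn^{3/2}}{k^4}+\frac{n^2}{k^4}+\frac{n^{5/2}}{k^4}\sqrt{\frac KD}.
\]
If one of the first two terms is the largest, we are done.
Otherwise \((D/K)^{3/2}\lesssim n^{5/2}/k^4\), which gives \(D/K\lesssim n^{5/3}/k^{8/3}\).
\end{proof}

\section{Consequences for Hashing and Arithmetic Kakeya}
\label{sec:consequences}

\subsection{Sharp Moments for Real Linear Hashing}

\begin{corollary}
\label{cor:moments}
For every fixed \(q\ge8/3\),
\[
 \sup_{X\subseteq\Z,\ |X|=n}\E_a\bigl[\maxload_X(\hreal_a)^q\bigr]=n^{q-2+o(1)}.
\]
In particular, uniformly over all sets \(X\) of \(n\) integers,
\[
 \min_a\maxload_X(\hreal_a)\le\E_a\bigl[\maxload_X(\hreal_a)\bigr]\le n^{1/4+o(1)}.
\]
\end{corollary}

\begin{proof}
For every \(\varepsilon>0\), Theorem~\ref{thm:main} gives
\[
 \E[L^q]\le\sum_{k=1}^nqk^{q-1}\Pr[L\ge k]
 \le qC_\varepsilon n^{2/3+\varepsilon}\sum_{k=1}^nk^{q-11/3}
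 =O_{q,\varepsilon}(n^{q-2+\varepsilon}\log n).
\]
For the lower bound, take \(X=[n]\), for which \(L(a)=n\) whenever \(a<n^{-2}\).
The last assertion follows from \(\E[L]\le\E[L^{8/3}]^{3/8}\).
\end{proof}

\subsection{Modular Linear Hashing}

The passage to discrete seeds follows the comparison in \cite[Section 3]{BCKKW}.
Because we can afford a constant factor, we need only \(p\ge nu\).

\begin{corollary}
\label{cor:modular}
Let \(2\le n\le u\), and let \(X\subseteq[u]\) have size \(n\).
\begin{enumerate}
\item For every prime \(p\ge nu\), we have \(\E_{s,t}[\maxload_X(\hmod_{s,t})]\le n^{1/4+o(1)}\).
\item For every integer \(m\ge nu\), the same bound holds for the hash function
\[
 x\mapsto\bigl\lfloor n\cdot((sx+t)\bmod m)/m\bigr\rfloor
\]
with \(s,t\) uniform in \([m]\). This includes multiply--add--shift hashing.
\item If \(P\ge u\) and \(p\) is a uniformly random prime in \((P,2P]\), then
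\[
 \E_{p,s,t}[\maxload_X(\hmod_{s,t})]\le n^{1/4+o(1)}(\log P)^{3/8}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that the points \(\theta x\), for \(x\) in some \(S\subseteq X\), lie in an arc of length \(1/n\) modulo one.
If \(0\le a-\theta\le1/(nu)\), then the points \(ax\) lie in an arc of length less than \(2/n\).
Such an arc meets at most three bins, so
\begin{equation}
 |S|\le3L(a).
 \label{eq:transfer}
\end{equation}

The keys in bin \(i\) of \(\hmod_{s,t}\) satisfy \(sx+t\equiv i+n\lambda\pmod p\) for some integer \(0\le\lambda<p/n\).
Let \(j\in[p]\) satisfy \(nj\equiv s\pmod p\).
Then \(jx-\lambda\) is constant modulo \(p\) on the bin, so \eqref{eq:transfer} applies to every bin with \(\theta=j/p\).
Moreover, \(j\) is uniform in \([p]\).
If \(p\ge nu\), choose \(a\) uniformly in \([j/p,(j+1)/p)\).
Then \(a\) is uniform in \([0,1)\), and part 1 follows from Corollary~\ref{cor:moments}.
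Part 2 is the same argument with \(\theta=s/m\).

For part 3, the event \(s=0\) contributes at most \(n/P\le1\) to the expectation.
The intervals \([j/p,\ j/p+1/(4P^2))\), for primes \(p\in(P,2P]\) and \(1\le j<p\), are disjoint subsets of \([0,1)\), and their length is at most \(1/(nu)\).
Each pair \((p,j)\) occurs with probability \(O(\log P/P^2)\).
Averaging \eqref{eq:transfer} over the corresponding interval therefore gives
\[
 \E\bigl[\maxload_X(\hmod_{s,t})^{8/3}\,\mathbf 1[s\ne0]\bigr]=O(\log P)\cdot\E[L^{8/3}].
\]
Now apply Jensen's inequality and Corollary~\ref{cor:moments}.
\end{proof}

The coupling in this proof also transfers the tail bound of Theorem~\ref{thm:main} to the families in parts 1 and 2.

\subsection{Arithmetic Kakeya for Progressions of Cube-Root Length}

When the progressions are complete and the differences are \(1,\ldots,D\), the majorant \eqref{eq:mu} can be applied directly to a count of three-term progressions.

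\begin{theorem}
\label{thm:kakeya}
For every \(\varepsilon>0\) there is \(c_\varepsilon>0\) such that, for all integers \(k\ge8\) and \(D\ge1\),
\[
 F_k(D)\ge c_\varepsilon(kD)^{-\varepsilon}\min\bigl\{k^{3/2}D^{1/2},\ kD^{2/3}\bigr\}.
\]
In particular, \(F_{\lfloor D^\eta\rfloor}(D)\ge D^{1-o(1)}\) for every fixed \(\eta\ge1/3\).
\end{theorem}

\begin{proof}
Let \(X\) have size \(n\) and contain \(Q_y=\{x_y+\lambda y:\lambda\in[k]\}\) for each \(y\in Y=\{1,\ldots,D\}\).
Put \(\tau^*=\max_{v\le2kD}\tau(v)\).
Let \(A\) be the set of points lying in at least \(M=Dk/(2n)\) of the progressions, and let \(T\) count the triples \((z,z',z'')\in A\times X\times X\) with \(z+z''=2z'\).

There are at least \(Dk/2\) pairs \((z,y)\) with \(z\in A\cap Q_y\).
For each, at least \(\lfloor(k-1)/4\rfloor\ge k/8\) nonzero integers \(\lambda\) satisfy \(z+\lambda y,\ z+2\lambda y\in Q_y\).
A given pair \((z,\lambda y)\) arises from at most \(\tau^*\) values of \(y\).
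Hence \(T\ge Dk^2/(16\tau^*)\).

Define \(\mu\) by \eqref{eq:mu} with \(K=k\).
Since \(\mu\ge M/2\) on \(A\), inequality \eqref{eq:fejer} gives
\[
 \frac M2\,T
 \le\int_0^1\widehat\mu(\xi)\widehat X(-2\xi)\widehat X(\xi)\,d\xi
 \le\int_0^1\bigl(D+G(\xi)\bigr)\,\frac{|\widehat X(2\xi)|^2+|\widehat X(\xi)|^2}2\,d\xi.
\]
Every Fourier coefficient of \(G\) lies in \([0,\tau^*]\).
The last factor has mean \(n\), and its Fourier coefficients are nonnegative with sum \(n^2\).
So the right side is at most \(Dn+\tau^*n^2\), and
\[
 \frac{D^2k^3}{64\tau^*n}\le Dn+\tau^*n^2.
\]
It follows that \(n^2\ge Dk^3/(128\tau^*)\) or \(n^3\ge D^2k^3/(128(\tau^*)^2)\).
The divisor bound completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADMPT}
N.~Alon, M.~Dietzfelbinger, P.~B. Miltersen, E.~Petrank, and G.~Tardos.
Linear hash functions.
\emph{J. ACM} 46 (1999), 667--683.

\bibitem{AP}
N.~Alon and Y.~Peres.
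Uniform dilations.
\emph{Geom. Funct. Anal.} 2 (1992), 1--28.

\bibitem{AwP}
B.~Awerbuch and D.~Peleg.
Sparse partitions.
In \emph{Proc. FOCS}, 1990.

\bibitem{BCKKW}
A.~Bakshi, A.~Conway, H.~Koml\'os, W.~Kuszmaul, and A.~Westover.
Lower bounds for linear hashing via arithmetic Kakeya.
arXiv:2608.24866, 2026.

\bibitem{CKR}
G.~Calinescu, H.~Karloff, and Y.~Rabani.
Approximation algorithms for the 0-extension problem.
In \emph{Proc. SODA}, 2001.

\bibitem{CW}
J.~L. Carter and M.~N. Wegman.
Universal classes of hash functions.
\emph{J. Comput. System Sci.} 18 (1979), 143--154.

\bibitem{DD}
M.~Dhar and Z.~Dvir.
Linear hashing with \(\ell_\infty\) guarantees and two-sided Kakeya bounds.
\emph{TheoretiCS} 3 (2024).

\bibitem{Dietz}
M.~Dietzfelbinger.
Universal hashing and \(k\)-wise independent random variables via integer arithmetic without primes.
In \emph{Proc. STACS}, 1996.

\bibitem{FHK}
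J.~M. Fraser, T.~L.~J. Harris, and N.~G. Kroon.
On the Fourier dimension of \((d,k)\)-sets and Kakeya sets with restricted directions.
arXiv:2105.11414, 2021.

\bibitem{GP}
S.~Gilboa and R.~Pinchasi.
On the union of arithmetic progressions.
\emph{SIAM J. Discrete Math.} 28 (2014). arXiv:1310.4348.

\bibitem{GR}
B.~Green and I.~Z. Ruzsa.
On the arithmetic Kakeya conjecture of Katz and Tao.
\emph{Period. Math. Hungar.} 78 (2019). arXiv:1712.02108.

\bibitem{JKZ}
M.~Jaber, V.~M. Kumar, and D.~Zuckerman.
Linear hashing is optimal.
In \emph{Proc. STOC}, 2025.

\bibitem{KT}
N.~H. Katz and T.~Tao.
New bounds for Kakeya problems.
\emph{J. Anal. Math.} 87 (2002), 231--263.

\bibitem{Knudsen}
M.~B.~T. Knudsen.
Linear hashing is awesome.
In \emph{Proc. FOCS}, 2016. arXiv:1706.02783.

\bibitem{KRS}
S.~V. Konyagin, I.~Z. Ruzsa, and W.~Schlag.
On uniformly distributed dilates of finite integer sequences.
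\emph{J. Number Theory} 82 (2000), 165--187.

\bibitem{Montgomery}
H.~L. Montgomery.
\emph{Ten Lectures on the Interface Between Analytic Number Theory and Harmonic Analysis}.
American Mathematical Society, 1994.

\bibitem{Oberlin}
D.~M. Oberlin.
Restricted Radon transforms and unions of hyperplanes.
\emph{Rev. Mat. Iberoam.} 22 (2006), 977--992.

\bibitem{ST}
E.~Szemer\'edi and W.~T. Trotter.
Extremal problems in discrete geometry.
\emph{Combinatorica} 3 (1983), 381--392.

\bibitem{Wolff}
T.~Wolff.
An improved bound for Kakeya type maximal functions.
\emph{Rev. Mat. Iberoam.} 11 (1995), 651--674.

\bibitem{Zamir}
O.~Zamir.
Preprint, 2026; cited in \cite{BCKKW} as concurrent work.

\end{thebibliography}

\appendix
\section{Two Arithmetic Lemmas}
\label{app:lemmas}

This appendix proves Lemmas~\ref{lem:dilates} and~\ref{lem:candidates}.
Both replace the divisor bound in situations where the integers involved may be arbitrarily large.

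\begin{proof}[Proof of Lemma~\ref{lem:dilates}]
We may assume \(f\ge0\).
Regard \(\mathbb Q^\times\) as a discrete abelian group, and let \(\chi\) be a Haar-random character of it.
Put
\[
 U=\sum_vf(v)\chi(v),\qquad W=\sum_{0<|b|\le H}\chi(b).
\]
By orthogonality, the sum to be bounded equals \(\E|UW|^2\), and \(\E|U|^2=\|f\|_2^2\).
Also \(|U|^2\le N\|f\|_2^2\) for every \(\chi\).

Let \(r=\lceil1/\varepsilon\rceil\).
The moment \(\E|W|^{2r}\) counts the solutions of \(b_1\cdots b_r=b_1'\cdots b_r'\) with \(0<|b_i|,|b_i'|\le H\).
Once the left side is chosen, each \(b_i'\) must divide it.
Hence
\[
 \E|W|^{2r}\le(2H)^r\Bigl(2\max_{m\le H^r}\tau(m)\Bigr)^r=O_r(H^{r+1}).
\]
By H\"older's inequality,
\[
 \E|UW|^2
 \le\bigl(\E|U|^2\bigr)^{1-1/r}\bigl(\E|U|^2|W|^{2r}\bigr)^{1/r}
 =O_r\bigl((NH)^{1/r}H\|f\|_2^2\bigr).\qedhere
\]
\end{proof}

For Lemma~\ref{lem:candidates}, we cover \(V\) by clusters within which all ratios have polynomial height.
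This is a sparse cover in the sense of Awerbuch and Peleg~\cite{AwP}, and we build it from random orderings, as in \cite{CKR}.

\begin{proof}[Proof of Lemma~\ref{lem:candidates}]
Join two elements of \(V\) by an edge if their ratio has height at most \(n^4\), and let \(\Ball(v,r)\) be the ball of radius \(r\) about \(v\) in this graph.
Put \(\ell=\lceil1/\varepsilon\rceil\), and take \(\lceil2n^{1/\ell}\ln n\rceil\) independent uniformly random orderings of \(V\).
Let \(C(v)\) consist of the first element of \(\Ball(v,r)\) in each ordering, for each \(1\le r\le2\ell\).
Then \(|C(v)|\lesssim1\), and \(v/c\) has height at most \(n^{8\ell}\) for every \(c\in C(v)\).

We claim that the orderings can be chosen so that, for each \(v_0\in V\), the sets \(C(v)\) with \(v\in\Ball(v_0,1)\) have a common element.
Since \(|V|\le n\), some \(r\in\{0,2,\ldots,2\ell-2\}\) satisfies
\[
 |\Ball(v_0,r+2)|\le n^{1/\ell}|\Ball(v_0,r)|.
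\]
In one ordering, the first element \(c\) of \(\Ball(v_0,r+2)\) lies in \(\Ball(v_0,r)\) with probability at least \(n^{-1/\ell}\).
In that event \(c\in C(v)\) for every \(v\in\Ball(v_0,1)\), because
\[
 \Ball(v_0,r)\subseteq\Ball(v,r+1)\subseteq\Ball(v_0,r+2).
\]
All the orderings fail for \(v_0\) with probability at most \(n^{-2}\), so a union bound proves the claim.
Fix such orderings.

For \(c\in C(v)\), write \(v/c=\alpha/\beta\) in lowest terms with \(\beta>0\), and note that \(\beta\) divides \(c\).
Place in \(Y(v)\) every number \(d|c|/\beta\) for which \(d\) is a positive divisor of \(\alpha\).
Since \(|\alpha|\le n^{8\ell}\), the divisor bound gives \(|Y(v)|\lesssim1\).

Now let \(y_0\) and \(V_0\) be as in the statement.
The set \(V_0\) is a clique in our graph, so some \(c\) belongs to \(C(v)\) for every \(v\in V_0\).
The ratio \(y_0/c\) has height at most \(n^{8\ell+4}\); let \(\beta_0\) be its reduced denominator.
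Each \(v\in V_0\) is an integer multiple of \(y_0\), so the reduced denominator of \(v/c\) divides \(\beta_0\).
For large \(n\) we have \(\tau(\beta_0)\le n^\varepsilon\).
Thus there is a set \(V_1\subseteq V_0\) of size at least \(n^{-\varepsilon}|V_0|\) on which this denominator takes a single value \(\beta\).
Writing \(v=\alpha_vc/\beta\) for \(v\in V_1\), we obtain
\[
 \gcd(V_1)=\frac{|c|}\beta\,\gcd\{\alpha_v:v\in V_1\},
\]
which belongs to \(Y(v)\) for every \(v\in V_1\).
\end{proof}

\end{document}
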